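\documentclass[12pt]{scrartcl}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\usepackage[hidelinks]{hyperref}

\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\bj}{\boldsymbol{j}}
\newcommand{\bk}{\boldsymbol{k}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mix}{\mathrm{mix}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{table}{section}

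\title{Hyperbolic Wavelet Regression with Unknown ANOVA Terms at the Optimal Sample Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We recover a $d$-variate function from its values at independent uniform points, without knowing which ANOVA terms are present or how finely each has to be resolved. Wavelet regression on a prescribed index set of size $N$ uses about $N\log N$ samples. We show that $O(N(\log N+\nu\log d))$ samples suffice to compete with the best index set of size $N$ that consists of wavelet levels with at most $\nu$ interacting variables. This holds for every $f\in L_2$, with high probability and with an error factor arbitrarily close to one. For large $d$ the sample size is optimal. The algorithm works for any orthogonal system with bounded blocks. In particular, $O(k\log n)$ random samples suffice for the $k$-sparse Fourier transform on every abelian group of order $n$, which removes a factor $\log k$ from the best bound known to us in arbitrary dimension. Finally, we show that bounded smooth functions of low superposition dimension can be recovered from $O(\log d)$ samples even if all their ANOVA terms are present.
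\end{abstract}

\section{Introduction}
Let $f$ be a function on the torus $\T^d$ that is known only at $M$ independent, uniformly distributed nodes. We work in the \emph{randomized setting}: $f$ is fixed, and the $L_2$-error should be small with high probability. Lippert, Potts and Ullrich \cite{LPU} fit such data by least squares with $N$ prescribed tensor product wavelets, which is stable for $M\gtrsim N\log N$.

In high dimensions everything depends on which wavelets are prescribed. Suppose that $f$ has mixed smoothness $s$ and that its ANOVA decomposition contains only terms $f_{\bu}$ with $\bu\in U$, each involving at most $\nu$ variables. Then about $|U|\,2^nn^{\nu-1}$ wavelets give an error of order $2^{-ns}$. But $U$ is rarely known. The method of \cite{LPU} first fits all terms of order at most $\nu$ and then discards those with small estimated variance. It needs more than $\binom d\nu$ samples, however few terms are active, and its selection step is supported by experiments only.

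We prove that the index set can be learned at almost no extra cost. Let $E_N(f)$ be the error of the best approximation of $f$ from a union of wavelet levels of order at most $\nu$ and total size at most $N$, see \eqref{eq:EN}. Algorithm~\ref{alg:1} returns a function $\tilde f$ with
\begin{equation}\label{eq:intro}
\P\Big(\norm{f-\tilde f}_{L_2}^2\le(1+\eps)\,E_N(f)^2\Big)\ge1-\delta
\quad\text{from}\quad
M\lesssim\frac N\eps\Big(\log\frac{2N}\delta+\nu\log(2d)\Big)
\end{equation}
samples, see Corollary~\ref{cor:wavelet}. The constant is absolute, and nothing is assumed about $f$ beyond $f\in L_2(\T^d)$. In the example above, the factor $\binom d\nu$ is replaced by $|U|$, and all sensitivity indices are computed with a guaranteed error. For fixed $\nu$ and large $d$, no method can improve the dependence on $N$, $\eps$ and $d$.

Our main result, Theorem~\ref{thm:main}, is the version of \eqref{eq:intro} for an arbitrary system of orthogonal blocks. For the characters of an abelian group of order $n$ it gives a sparse Fourier transform from $O(k\log n)$ samples. This order was reached by Indyk and Kapralov \cite{IK} in fixed dimension. In arbitrary dimension, the best bound we are aware of is $O(k\log k\log n)$, due to Nakos, Song and Wang \cite{NSW}.

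The usual way to handle an unknown index set is to make the sample good for all index sets at once. For general systems this provably costs a further logarithm \cite{BLLMR}. We instead add blocks in phases and use two observations. First, if new blocks are tested on fresh samples, then all accepted blocks lie in one set of size $2N$ that depends only on $f$. A single sample that is stable on this set can be reused for every refit. Second, a test needs many fresh samples only if the remaining error is spread over many small contributions, and these are removed within a bounded number of phases. The samples can thus be charged to the accepted blocks, and their total does not depend on the number of phases.

One may ask what happens if there is no small set $U$. On the unit ball of the space $H^{s,\nu}_{\mix}(\T^d)$ of \cite{LPU}, order $d^\nu$ samples are then unavoidable. Theorem~\ref{thm:bounded} shows that this changes as soon as $f$ is bounded. In particular, for functions with bounded mixed derivative and superposition dimension $\nu\ge2$, the accuracy $a$ is reached from
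\[
M\lesssim a^{-2\nu}\log(2d/a)
\]
samples, and the exponent $2\nu$ is optimal.

Section~\ref{sec:anova} collects what we need about ANOVA terms and wavelets. Section~\ref{sec:regression} contains the algorithm, its analysis, the lower bound and a comparison with earlier work. Section~\ref{sec:applications} treats the ANOVA applications, and Section~\ref{sec:cost} discusses cost and limitations.

\subsection{Notation}
We write $\T=\mathbb R/\mathbb Z$ and $[d]=\{1,\dots,d\}$. A norm without subscript is the $L_2$-norm, and $\log$ is the natural logarithm. The relation $X\lesssim Y$ means $X\le CY$. Constants never depend on $d$.

\section{The ANOVA decomposition and wavelet levels}\label{sec:anova}
Every $f\in L_2(\T^d)$ is uniquely a sum $f=\sum_{\bu\subseteq[d]}f_{\bu}$, where $f_{\bu}$ depends only on the variables $x_i$, $i\in\bu$, and has mean zero in each of them. These \emph{ANOVA terms} are orthogonal. The variance and the global sensitivity indices are
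\[
\sigma^2(f)=\sum_{\bu\ne\varnothing}\norm{f_{\bu}}^2,\qquad
\rho(\bu,f)=\frac{\norm{f_{\bu}}^2}{\sigma^2(f)}\quad(\bu\neq\varnothing).
\]
We say that $f$ has \emph{superposition dimension at most $\nu$} if $f_{\bu}=0$ for $|\bu|>\nu$. In terms of Fourier coefficients,
\[
\norm f_{H^s_{\mix}}^2=\sum_{\bk\in\mathbb Z^d}|c_{\bk}(f)|^2\prod_{i=1}^d(1+k_i^2)^s=\sum_{\bu}\norm{f_{\bu}}_{H^s_{\mix}}^2 .
\]

We use the wavelets of \cite{LPU}, for instance those of Chui--Wang or Daubechies. Thus $\psi$ is real, bounded, supported in $[0,A]$, and has $m\ge1$ vanishing moments. Let $\psi_{j,k}$ be the $1$-periodization of $2^{j/2}\psi(2^j\cdot-k)$. For $j\ge0$, the functions $\psi_{j,k}$, $0\le k<2^j$, form a Riesz basis of their span $W_j$, with bounds independent of $j$. The lower bound is denoted by $\gamma$. Together with the constants $W_{-1}$, the spaces $W_j$ decompose $L_2(\T)$ orthogonally.

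For $\bj\in\{-1,0,1,\dots\}^d$ put
\[
\bu(\bj)=\{i:j_i\ge0\},\qquad |\bj|_1=\sum_{i\in\bu(\bj)}j_i,\qquad W_{\bj}=W_{j_1}\otimes\dots\otimes W_{j_d}.
\]
The \emph{level} $W_{\bj}$ has dimension $2^{|\bj|_1}$ and the basis $\psi_{\bj,\bk}=\prod_{i\in\bu(\bj)}\psi_{j_i,k_i}(x_i)$. If $Q_{\bj}$ is the orthogonal projection onto it, then $f_{\bu}=\sum_{\bu(\bj)=\bu}Q_{\bj}f$. We measure the size of a level by
\begin{equation}\label{eq:weights}
\omega_{\bj}=\kappa^{|\bu(\bj)|}\,2^{|\bj|_1},\qquad \kappa=\max\big\{1,(A+1)^2\norm\psi_\infty^2/\gamma\big\}.
\end{equation}

\begin{lemma}\label{lem:levels}
Every $h\in W_{\bj}$ satisfies $|h(x)|^2\le\omega_{\bj}\norm h^2$ for all $x$. The set
\[
\D_{\nu,N}=\{\bj:|\bu(\bj)|\le\nu,\ \omega_{\bj}\le N\}
\]
has at most $(2d+1)^\nu N$ elements.
\end{lemma}
\begin{proof}
In one variable, $\sum_k|\psi_{j,k}(x)|\le2^{j/2}(A+1)\norm\psi_\infty$, so the first claim follows from the lower Riesz bound. The best constant at a point $x$ is the sum of the squares of an orthonormal basis at $x$, and is therefore multiplicative under tensor products. For the second claim let $n=\lfloor\log_2N\rfloor$. A set $\bu$ of size $r$ carries $\binom{n+r}r\le2^rN$ levels with $|\bj|_1\le n$, and $\sum_{r\le\nu}\binom dr2^r\le(2d+1)^\nu$.
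\end{proof}

For $0<s<m$, \cite[Section 3.3]{LPU} shows that truncation to $|\bj|_1\le n$ has $L_2$-error $\lesssim2^{-ns}\norm g_{H^s_{\mix}}$ for functions $g$ of a fixed number of variables. Apply this to each ANOVA term and sum the squares. For $f$ of superposition dimension at most $\nu$ we obtain
\begin{equation}\label{eq:jackson}
\sum_{|\bj|_1>n}\norm{Q_{\bj}f}^2\le C(\psi,s,\nu)\,2^{-2ns}\norm f_{H^s_{\mix}}^2 .
\end{equation}

\section{Regression with an unknown index set}\label{sec:regression}
Only orthogonality and the pointwise bound of Lemma~\ref{lem:levels} matter in this section.

\begin{definition}
Let $(\Omega,\mu)$ be a probability space and $\D$ a finite nonempty set. A \emph{block system} is a family $(W_j)_{j\in\D}$ of mutually orthogonal, finite-dimensional spaces of real or complex functions in $L_2(\mu)$, with weights $\omega_j\ge1$ such that
\[
|h(x)|^2\le\omega_j\norm h^2\qquad(h\in W_j,\ x\in\Omega).
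\]
Let $Q_j$ be the orthogonal projection onto $W_j$. For $J\subseteq\D$ we write $W_J=\bigoplus_{j\in J}W_j$, $P_J=\sum_{j\in J}Q_j$ and $\omega(J)=\sum_{j\in J}\omega_j$. For $N\in\N$ put
\begin{equation}\label{eq:EN}
E_N(f)=\min_{\omega(J)\le N}\norm{f-P_Jf}.
\end{equation}
\end{definition}

If $(\varphi_{j,k})_k$ is an orthonormal basis of $W_j$, the condition says that $\sum_k|\varphi_{j,k}(x)|^2\le\omega_j$. Hence $|h(x)|^2\le\omega(J)\norm h^2$ on $W_J$, and $\dim W_J\le\omega(J)$. Blocks with $\omega_j>N$ do not affect $E_N(f)$, and we assume that they have been removed. All nodes are drawn independently from $\mu$.

\subsection{Tools from probability theory}
The first tool is the standard consequence of the matrix Chernoff inequality \cite[Theorem 1.1]{Tropp}, see also \cite{CDL}.

\begin{theorem}\label{thm:chernoff}
Let $V$ be a linear space on which $|h(x)|^2\le K\norm h^2$ for all $x$. With probability at least $1-2Ke^{-M/(10K)}$, independent nodes $x_1,\dots,x_M$ satisfy
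\[
\tfrac12\norm h^2\le\frac1M\sum_{i=1}^M|h(x_i)|^2\le\tfrac32\norm h^2\qquad\text{for all }h\in V.
\]
\end{theorem}

The second tool concerns a sum $Z$ of independent random variables with values in $[0,1]$. Since $2^t\le1+t$ on $[0,1]$,
\begin{equation}\label{eq:scalar}
\E Z\le L/4\quad\Longrightarrow\quad\P(Z\ge L/2)\le2^{-L/2}e^{L/4}\le e^{-L/12}.
\end{equation}

\subsection{Fitting and probing}
Fix $L\in\N$ and draw a sample $\X$ of $50NL$ nodes, counted with multiplicity. For $Y\subseteq\X$ let
\[
\langle v,w\rangle_Y=\frac1{|\X|}\sum_{x\in Y}v(x)\overline{w(x)},\qquad\norm v_Y^2=\langle v,v\rangle_Y.
\]
A function in $L_2$ may be very large at a few nodes. We therefore replace least squares by a fit of Huber type \cite{Huber}. Define the norm
\[
\norm v_\star=\min_{v=v'+v''}\Big(\norm{v'}_\X+\frac{\sqrt N}{|\X|}\sum_{x\in\X}|v''(x)|\Big)
\]
on vectors indexed by $\X$. For $S\subseteq\D$, the \emph{fit} and its \emph{trimmed residual} are
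\begin{equation}\label{eq:fit}
g_S\in\operatorname*{arg\,min}_{g\in W_S}\norm{f-g}_\star,\qquad
t_S=\min_{O'\subseteq\X,\ |O'|\le L}\norm{f-g_S}_{\X\setminus O'}.
\end{equation}
The first is a convex problem. The second is computed by dropping the $L$ largest residuals. The next lemma allows one sample to serve all subsets of a fixed set.

\begin{lemma}\label{lem:fit}
Let $T\subseteq\D$ be fixed, $\omega(T)\le2N$ and $\eta\ge\norm{f-P_Tf}$. For $S\subseteq T$ put $b_S=\norm{P_{T\setminus S}f}$ and $h_S=P_Tf-g_S$. With probability at least $1-5Ne^{-L/12}$, all $S\subseteq T$ satisfy
\begin{align}
b_S&\le\norm{h_S}\le7b_S+17\eta,\label{eq:fit1}\\
0.6\norm{h_S}-2\eta&\le t_S\le1.3\norm{h_S}+2\eta.\label{eq:fit2}
\end{align}
\end{lemma}
\begin{proof}
Let $q=f-P_Tf$. By Theorem~\ref{thm:chernoff}, except with probability $4Ne^{-5L/2}$, we have $\frac12\norm h^2\le\norm h_\X^2\le\frac32\norm h^2$ on $W_T$. A single node contributes at most $\norm h^2/(25L)$ to $\norm h^2_\X$. Thus
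\begin{equation}\label{eq:remove}
\norm h_Y^2\ge\Big(\frac12-\frac r{25}\Big)\norm h^2\qquad\text{if }h\in W_T\text{ and }|\X\setminus Y|\le rL.
\end{equation}
For $\eta>0$ put $\theta=4|\X|\eta^2/L$ and apply \eqref{eq:scalar} to $Z=\sum_{x\in\X}\min\{1,|q(x)|^2/\theta\}$. Except with probability $e^{-L/12}$, the set $O=\{x\in\X:|q(x)|^2>\theta\}$ satisfies
\[
|O|\le L,\qquad\norm q_{\X\setminus O}\le2\eta.
\]
For $\eta=0$ this holds almost surely with $O=\varnothing$. Neither event depends on $S$, and we assume both.

Fix $S\subseteq T$ and write $h=h_S$, so that $f-g_S=q+h$. The lower bound in \eqref{eq:fit1} holds because $g_S\in W_S$. For the upper bound we may assume $h\ne0$. Put $B=\frac{\sqrt N}{|\X|}\sum_{x\in O}|q(x)|$. Comparing $g_S$ with $P_Sf$ gives
\begin{equation}\label{eq:upper}
\norm{q+h}_\star\le\norm{q+P_{T\setminus S}f}_\star\le B+2\eta+1.23\,b_S.
\end{equation}
Define $w=\sqrt N\,q/|q|$ on $O$ and $w=h/(2\norm h)$ on $\X\setminus O$. Then $|w|\le\sqrt N$ and $\norm w_\X^2\le\frac1{50}+\frac38\le1$. Consequently $\Re\langle v,w\rangle_\X\le\norm v_\star$ for every $v$. Using $|h|\le\sqrt{2N}\norm h$ on $O$, and \eqref{eq:remove} with $r=1$, we find
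\[
\norm{q+h}_\star\ge B-\frac{\sqrt2}{50}\norm h+\frac{\norm h^2_{\X\setminus O}-2\eta\norm h_\X}{2\norm h}\ge B+0.2\norm h-1.23\,\eta.
\]
The term $B$ cancels against \eqref{eq:upper}, and \eqref{eq:fit1} follows.

The upper bound in \eqref{eq:fit2} follows by taking $O'=O$. For the lower bound, restrict to $\X\setminus(O\cup O')$ and use \eqref{eq:remove} with $r=2$.
\end{proof}

To find new blocks we estimate all $Q_jf$ by a median of means \cite{NY}. Let $g\in W_\D$ be a known function and $\ell\in\N$. A \emph{probe of $g$ of length $\ell$} draws $L$ groups of $\ell$ fresh nodes. For every group $x_1,\dots,x_\ell$ and every $j\in\D$ it forms
\[
y_j=Q_jg+\sum_k\Big(\frac1\ell\sum_{i=1}^\ell(f-g)(x_i)\,\overline{\varphi_{j,k}(x_i)}\Big)\varphi_{j,k}\in W_j.
\]
Among the $L$ copies of $y_j$, it returns a copy $z_j$ that is the centre of a smallest closed ball containing more than half of them. We call the probe \emph{accurate} if
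\begin{equation}\label{eq:accurate}
\norm{z_j-Q_jf}\le6\norm{f-g}\sqrt{\omega_j/\ell}\qquad\text{for all }j\in\D.
\end{equation}

\begin{lemma}\label{lem:probe}
Conditionally on all earlier samples, a probe is accurate with probability at least $1-|\D|e^{-L/12}$.
\end{lemma}
\begin{proof}
We have $\E y_j=Q_jf$ and $\E\norm{y_j-Q_jf}^2\le\omega_j\norm{f-g}^2/\ell$. Each copy therefore lies within $R=2\norm{f-g}\sqrt{\omega_j/\ell}$ of $Q_jf$ with probability at least $3/4$. By \eqref{eq:scalar}, more than half of the copies do so, except with probability $e^{-L/12}$. The ball selected around $z_j$ then has radius at most $2R$ and contains one of these copies. Hence $\norm{z_j-Q_jf}\le3R$. A union bound over $j$ finishes the proof.
\end{proof}

\subsection{Stagewise regression}
Algorithm~\ref{alg:1} combines the two procedures. Its numerical constants are chosen to keep the proof short.

\begin{algorithm}[ht]
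\caption{Stagewise regression}\label{alg:1}
\vspace{1mm}
\begin{tabular}{lll}
\textbf{Input:}&$N\in\N$&size of the competing index sets\\
&$\eps,\delta\in(0,1]$&accuracy and failure probability\\
&$(x_i,f(x_i))_{i\ge1}$&values at independent nodes
\end{tabular}
\begin{algorithmic}[1]
\STATE Put $L=\lceil12\log(60N^2|\D|/\delta)\rceil$, $C_0=5\cdot10^{10}$ and $S=\varnothing$. Draw a sample $\X$ of size $50NL$.
\STATE Repeat the following \emph{phase}.\\
(a) Compute $g_S$ and $t_S$ from $\X$ by \eqref{eq:fit}.\\
(b) For $\ell=1,2,4,\dots$ probe $g_S$ with length $\ell$ and set
\[
\Delta=\big\{j\notin S:\norm{z_j}>24\,t_S\sqrt{\omega_j/\ell}\big\},
\]
until the probe is \emph{successful}, that is, $\sum_{j\in\Delta}\norm{z_j}^2>t_S^2/450$.\\
(c) Replace $S$ by $S\cup\Delta$.\\
Stop, keeping the current $S$, as soon as the next probe would raise the sum of all lengths above $C_0N$, or the next replacement would give $\omega(S)>2N$.
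\STATE Compute the fit $g=g_S$ from a new sample of size $50NL$.
\STATE Probe $g$ with length $\lceil C_0N/\eps\rceil$. Sort $\D$ by decreasing $\norm{z_j}/\sqrt{\omega_j}$. Let $\tilde J$ be the shortest initial segment with $\omega(\tilde J)\ge3N$, or $\tilde J=\D$ if there is none.
\end{algorithmic}
\begin{tabular}{ll}
\textbf{Output:}&the estimates $(z_j)_{j\in\D}$ of step 4 and $\tilde f=\sum_{j\in\tilde J}z_j$
\end{tabular}
\end{algorithm}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every block system, Algorithm~\ref{alg:1} uses at most
\[
M=C\,\frac N\eps\,\log\frac{2N|\D|}\delta
\]
samples and returns $\tilde f\in W_{\tilde J}$ with $\omega(\tilde J)\le4N$. For every $f\in L_2(\mu)$, with probability at least $1-\delta$,
\begin{equation}\label{eq:main}
\norm{f-\tilde f}^2\le(1+\eps)E_N(f)^2
\qquad\text{and}\qquad
\max_{j\in\D}\frac{\norm{z_j-Q_jf}^2}{\omega_j}\le\frac\eps N\,E_N(f)^2.
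\end{equation}
\end{theorem}

\begin{proof}
The algorithm draws at most $(100N+C_0N+\lceil C_0N/\eps\rceil)L$ nodes. The bound on $\omega(\tilde J)$ follows from $\omega_j\le N$.

Write $\eta=E_N(f)$ and $a_j=\norm{Q_jf}$, and let $J^*$ attain the minimum in \eqref{eq:EN}. Define the deterministic set
\[
T=J^*\cup\{j\in\D:a_j^2>\omega_j\eta^2/N\}.
\]
Since $\sum_{j\notin J^*}a_j^2\le\eta^2$, we have $\omega(T)\le2N$, also when $\eta=0$. Moreover $\norm{f-P_Tf}\le\eta$. Call $S$ \emph{unfinished} if $S\subseteq T$ and $b_S>200\eta$, with $b_S$ as in Lemma~\ref{lem:fit}.

For the analysis we let step~2 run without its two stopping rules, on its own sequence of nodes. We assume that the conclusion of Lemma~\ref{lem:fit} holds for $T$ and that the first $42N^2$ probes are accurate. We will see that the stopping rules cannot intervene while $S$ is unfinished.

\emph{Step 1: a single phase.}
Let $S$ be unfinished and write $b=b_S$, $t=t_S$. By Lemma~\ref{lem:fit}, $200\eta<b\le\norm{h_S}\le7.1b$ and $0.59\norm{h_S}\le t\le1.31\norm{h_S}$. Since $b\le\norm{f-g_S}\le1.005\norm{h_S}$, this gives
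\begin{equation}\label{eq:scale}
\tfrac12b\le\tfrac12\norm{f-g_S}\le t\le10b.
\end{equation}
Consider an accurate probe of length $\ell$ and put $\tau_j=12t\sqrt{\omega_j/\ell}$. By \eqref{eq:accurate} and \eqref{eq:scale}, $\norm{z_j-Q_jf}\le\tau_j$, while the threshold defining $\Delta$ is $2\tau_j$. Therefore
\begin{align}
a_j>\tau_j\quad\text{and}\quad\tfrac12\norm{z_j}\le a_j\le\tfrac32\norm{z_j}&\qquad\text{for }j\in\Delta,\label{eq:accepted}\\
a_j^2\le9\tau_j^2\le2^{17}b^2\omega_j/\ell&\qquad\text{for }j\notin S\cup\Delta.\notag
\end{align}
If the probe is unsuccessful, then $\sum_{j\in\Delta}a_j^2\le\frac94\cdot\frac{t^2}{450}\le\frac12b^2$. The set $F=T\setminus(S\cup\Delta)$ then satisfies
\begin{equation}\label{eq:spread}
\sum_{j\in F}a_j^2\ge\tfrac12b^2,\qquad a_j^2\le2^{17}b^2\omega_j/\ell\quad(j\in F).
\end{equation}
As $\omega(F)\le2N$, this forces $\ell\le2^{19}N$. Hence the phase ends with a successful probe of length $\ell\le2^{20}N$, after at most $21+\log_2N\le21N$ probes. For this last probe, \eqref{eq:accepted} and \eqref{eq:scale} show that every $j\in\Delta$ has
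\[
a_j^2>\frac{36\,b^2\omega_j}{2^{20}N}\ge\frac{\omega_j\eta^2}N.
\]
Thus $\Delta\subseteq T$. They also give $\sum_{j\in\Delta}a_j^2\ge\frac14\cdot\frac{t^2}{450}\ge b^2/7200$. In summary,
\begin{equation}\label{eq:progress}
\varnothing\ne\Delta\subseteq T\setminus S,\qquad b_{S\cup\Delta}^2\le\Big(1-\frac1{7200}\Big)b_S^2.
\end{equation}

\emph{Step 2: the total length of the probes.}
Let $S_0=\varnothing,S_1,\dots,S_P$ be the successive values of $S$, up to the first one that is not unfinished. By \eqref{eq:progress}, $S_P\subseteq T$ and $P\le|T|\le2N$. In particular, the probes used so far are among the first $42N^2$, as Step~1 requires.

Extend the sequence by $S_p=T$ for $p>P$ and write $b_p=b_{S_p}$. The inequality in \eqref{eq:progress} now holds for all consecutive terms. With $R=10^4$ we obtain
\begin{equation}\label{eq:quarter}
b_{p+R}^2\le e^{-R/7200}\,b_p^2\le\tfrac14b_p^2\qquad(p\ge0).
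\end{equation}
For $p<P$ let $\ell_p$ be the length of the successful probe in the phase that starts at $S_p$. We claim that
\begin{equation}\label{eq:charge}
\ell_p\le2^{20}\,\omega(S_{p+R}\setminus S_p).
\end{equation}
For $\ell_p=1$ this holds because $S_{p+1}\ne S_p$. Otherwise the probe of length $\ell_p/2$ was unsuccessful and provides a set $F\subseteq T\setminus S_p$ as in \eqref{eq:spread}. By \eqref{eq:quarter}, the indices of $F$ outside $S_{p+R}$ contribute at most $b_p^2/4$ to the sum in \eqref{eq:spread}. Hence
\[
\tfrac14b_p^2\le\sum_{j\in F\cap S_{p+R}}a_j^2\le\frac{2^{18}b_p^2}{\ell_p}\,\omega(S_{p+R}\setminus S_p),
\]
which proves \eqref{eq:charge}.

Each index of $T$ lies in $S_{p+R}\setminus S_p$ for at most $R$ values of $p$. The lengths within a phase add up to less than $2\ell_p$. The sum of all lengths before $S_P$ is reached is thus at most
\[
2\sum_{p<P}\ell_p\le2^{21}R\,\omega(T)\le C_0N.
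\]
So neither stopping rule applies before $S_P$ is reached.

\emph{Step 3: the output.}
Later phases can only enlarge $S$. The set produced by step~2 therefore satisfies $\omega(S)\le2N$ and
\[
\norm{f-P_Sf}\le\norm{f-P_Tf}+b_P\le201\eta.
\]
The sample in step~3 is independent of $S$. Lemma~\ref{lem:fit}, applied with $S$ in place of $T$, gives $\norm{f-g}\le18\cdot201\,\eta$. If the last probe is accurate, then
\[
\norm{z_j-Q_jf}\le\tau\sqrt{\omega_j}\quad(j\in\D),\qquad\text{where }\tau^2=\frac{\eps\eta^2}{12N}.
\]
This proves the second bound in \eqref{eq:main}. By orthogonality,
\[
\norm{f-\tilde f}^2\le\eta^2+\Big(\sum_{j\in J^*\setminus\tilde J}a_j^2-\sum_{j\in\tilde J\setminus J^*}a_j^2\Big)+4N\tau^2.
\]
If $\tilde J=\D$, the bracket is nonpositive. Otherwise $\omega(\tilde J\setminus J^*)\ge2N$. With $\vartheta=\min_{j\in\tilde J}\norm{z_j}/\sqrt{\omega_j}$, the bracket is then at most
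\[
N(\vartheta+\tau)^2-2N\max\{\vartheta-\tau,0\}^2\le8N\tau^2.
\]
In both cases $\norm{f-\tilde f}^2\le\eta^2+12N\tau^2=(1+\eps)\eta^2$.

We have used Lemma~\ref{lem:fit} twice and Lemma~\ref{lem:probe} at most $42N^2+1$ times. The total failure probability is at most $60N^2|\D|e^{-L/12}\le\delta$.
\end{proof}

\begin{remark}
Noisy data are covered as well. Suppose that we observe $y=f(x)+\xi$ with $\E(\xi\mid x)=0$ and $\E|\xi|^2=\varsigma^2<\infty$. Apply the theorem to the joint distribution of $(x,y)$ and the function $(x,y)\mapsto y$. The result is $\norm{f-\tilde f}^2\le(1+\eps)E_N(f)^2+\eps\varsigma^2$.
\end{remark}

The characters of a finite abelian group form a block system with $\omega_j=1$. This gives the following consequence.

\begin{corollary}\label{cor:fourier}
Let $G$ be an abelian group of order $n$ and $1\le k\le n$. Let $f\colon G\to\mathbb C$ have the vector of Fourier coefficients $c$, and let $c_{-k}$ be $c$ without its $k$ largest entries in modulus. From $C\eps^{-1}k\log(2n/\delta)$ values of $f$ at independent uniform points one can compute a vector $z$ and a $4k$-sparse vector $\tilde c$ such that, with probability at least $1-\delta$,
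\[
\norm{c-z}_{\ell_\infty}^2\le\frac\eps k\norm{c_{-k}}_{\ell_2}^2,\qquad
\norm{c-\tilde c}_{\ell_2}^2\le(1+\eps)\norm{c_{-k}}_{\ell_2}^2.
\]
The constant $C$ is absolute.
\end{corollary}

\subsection{Optimality of the sample size}
The following lower bound is the usual information-theoretic argument for sparse recovery, compare \cite{PW}. The role of noise is played by a rapidly oscillating part of $f$.

\begin{proposition}\label{prop:lower}
Consider a real block system on a nonatomic probability space. Suppose that $D$ of its blocks are nonzero and have weight at most $\omega_0\le N$. Put $k=\lfloor N/\omega_0\rfloor$ and assume $D\ge256k$. If a method uses $M$ independent samples and achieves $\norm{f-\tilde f}^2\le(1+\eps)E_N(f)^2$ with probability at least $3/4$ for every $f\in L_2(\mu)$, then
\[
M\ge\frac{k\log\lfloor D/k\rfloor}{108\,\eps}.
\]
\end{proposition}
\begin{proof}
Choose a unit vector $\varphi_j$ in each of the $D$ blocks. Form $k$ disjoint groups of $r=\lfloor D/k\rfloor$ indices, and consider the sets $S$ that contain one index from each group. Greedy selection gives a family $\mathcal S$ of at least $r^k/(2^kr^{k/2})\ge r^{k/4}$ such sets, any two of which differ in at least $k/2$ groups. The functions $f_S=3\sqrt{\eps/k}\sum_{j\in S}\varphi_j$ have norm $3\sqrt\eps$ and mutual distances at least $3\sqrt\eps$.

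Partition $\Omega$ into $H$ cells of equal measure. Let $\xi$ take independent standard Gaussian values on the cells, let $S$ be uniform in $\mathcal S$, and apply the method to $f=f_S+\xi$. Then $E_N(f)\le\norm\xi$, and $\norm\xi\to1$ in probability as $H\to\infty$.

Put $v=f_S-\tilde f$. The restriction of $\xi$ to the cells that contain a node has expected squared norm at most $M/H$. Conditionally on $v$, the other cells contribute to $\langle\xi,v\rangle$ a centred Gaussian variable of variance at most $\norm v^2/H$. Hence $|\langle\xi,v\rangle|\le o(1)\norm v$ in probability. The guarantee $\norm{v+\xi}^2\le(1+\eps)\norm\xi^2$ thus implies $\norm v<\frac32\sqrt\eps$ with probability at least $3/4-o(1)$. In this event $\tilde f$ determines $S$.

With probability $1-o(1)$ the nodes lie in distinct cells. So $S$ can also be identified, with probability at least $2/3$, from $M$ values of $f_S$ with independent standard Gaussian noise. These data have mutual information at most $9\eps M/2$ with $S$. Fano's inequality and $|\mathcal S|\ge4$ give
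\[
\tfrac92\,\eps M\ge\tfrac23\log|\mathcal S|-\log2\ge\tfrac16\log|\mathcal S|\ge\tfrac1{24}\,k\log r.\qedhere
\]
\end{proof}

\subsubsection*{Comparison to other work}
For a \emph{known} set $J$ with $\omega(J)\le N$, least squares gives a bound like \eqref{eq:main} in expectation from order $N\log N$ samples \cite{CDL}. See \cite{KU} for a survey. For unknown sets, an $L_2$-error bound in terms of the best $L_2$-approximation is in general possible only in probability \cite{CDD}.

For one-dimensional blocks, $\omega(J)$ is the weighted sparsity of Rauhut and Ward \cite{RW}, so Theorem~\ref{thm:main} also applies to sparse polynomial approximation. Methods based on restricted isometries use $N\log^2N\log|\D|$ samples or more \cite{HR,BDJR,RW}. Their guarantees hold for all functions at once, but involve an $\ell_1$-tail or the best approximation in $L_\infty$, as in \cite{JUV}. Adcock and Gupta \cite{AG} study universal recovery from independent samples for anisotropic classes. Cand\`es and Plan \cite{CP} reach $N\log|\D|$ samples for a fixed signal, again with an $\ell_1$-tail in the error. The sparse Fourier algorithms \cite{IK,NSW} have the guarantees of Corollary~\ref{cor:fourier} and run in time close to that of the FFT. The sample size in \cite{IK} grows at least exponentially with the dimension, and that in \cite{NSW} has the additional factor $\log k$.

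The outline of Algorithm~\ref{alg:1} is that of stagewise orthogonal matching pursuit \cite{DTDS}. Estimating a residual from fresh samples is familiar from the golfing scheme \cite{Gross} and from Monte Carlo approximation \cite{Krieg}. The balance between error reduction and the number of selected terms is reminiscent of Zhang's analysis of matching pursuit \cite{Zhang}. To our knowledge, the new point is the combination of one reusable fitting sample with tests whose total length is bounded by \eqref{eq:charge}.

\section{Computing the ANOVA decomposition}\label{sec:applications}
We return to the wavelet levels with the weights \eqref{eq:weights}. From now on $E_N(f)$ refers to the block system indexed by $\D_{\nu,N}$.

\begin{corollary}\label{cor:wavelet}
For every $f\in L_2(\T^d)$, Algorithm~\ref{alg:1} satisfies \eqref{eq:intro}. If $\delta=1/4$, $N\ge\kappa^\nu$, $d>\nu$ and $d\ge256N^2$, this sample size is optimal up to a factor depending only on $\psi$ and $\nu$.
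\end{corollary}
\begin{proof}
The upper bound is Theorem~\ref{thm:main} together with Lemma~\ref{lem:levels}. There are $\binom d\nu\ge d$ levels with $|\bu(\bj)|=\nu$ and $|\bj|_1=0$, each of weight $\kappa^\nu$. Proposition~\ref{prop:lower} therefore gives $M\gtrsim\eps^{-1}N\log d$.
\end{proof}

\subsection{Few active terms}
\begin{corollary}\label{cor:sparse}
Let $0<s<m$ and $f\in H^s_{\mix}(\T^d)$. Suppose that $f_{\bu}=0$ outside an unknown family $U$ of at most $K$ sets, each of size at most $\nu$. For $n\ge1$, Algorithm~\ref{alg:1} with $\eps=1$ and $N=\lceil2K\kappa^\nu2^n(n+1)^{\nu-1}\rceil$ uses
\[
M\lesssim K\,2^nn^{\nu-1}\big(n+\log(2dK/\delta)\big)
\]
samples. With probability at least $1-\delta$ it achieves $\norm{f-\tilde f}\lesssim2^{-ns}\norm f_{H^s_{\mix}}$. The constants depend only on $\psi$, $s$ and $\nu$. Moreover, whenever $\norm{f-\tilde f}<\sigma(f)$,
\begin{equation}\label{eq:gsi}
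\sum_{\bu\ne\varnothing}\big|\rho(\bu,f)-\rho(\bu,\tilde f)\big|\le\frac{2\norm{f-\tilde f}}{\sigma(f)}.
\end{equation}
\end{corollary}
\begin{proof}
The levels with $\bu(\bj)\in U$ and $|\bj|_1\le n$ have total weight at most $K\kappa^\nu\sum_{i\le n}2^i(i+1)^{\nu-1}\le N$. Now apply \eqref{eq:jackson} and Corollary~\ref{cor:wavelet}.

For \eqref{eq:gsi}, let $v$ and $w$ be the unit vectors in the directions of $(\norm{f_{\bu}})_{\bu\ne\varnothing}$ and $(\norm{\tilde f_{\bu}})_{\bu\ne\varnothing}$, and let $\theta$ be their angle. Before normalization the two vectors have distance at most $\norm{f-\tilde f}$, so $\sin\theta\le\norm{f-\tilde f}/\sigma(f)$. Finally, $\sum_{\bu}|v_{\bu}^2-w_{\bu}^2|\le\norm{v-w}_{\ell_2}\norm{v+w}_{\ell_2}=2\sin\theta$.
\end{proof}

In particular, thresholding the computed indices at half the smallest nonzero $\rho(\bu,f)$ identifies the active terms exactly, once the right-hand side of \eqref{eq:gsi} is below this threshold. Table~\ref{tab:samples} compares the sample sizes. Sparse additive models with noise are treated in \cite{RWY}, and \cite{DW} proposes a kernel method that learns the multivariable structure.

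\begin{table}[ht]\centering
\begin{tabular}{lcl}
\hline
method&$U$ known&order of $M$\\
\hline
least squares on the terms in $U$ \cite{LPU}&yes&$|U|\,2^nn^{\nu-1}(n+\log|U|)$\\
least squares on all terms of order $\le\nu$ \cite{LPU}&no&$\binom d\nu2^nn^{\nu-1}(n+\log d)$\\
Algorithm~\ref{alg:1}&no&$|U|\,2^nn^{\nu-1}(n+\log d)$\\
\hline
\end{tabular}
\caption{Samples used for an error of order $2^{-ns}$, with $\nu$ and $\delta$ fixed.}\label{tab:samples}
\end{table}

\subsection{Bounded functions}
We now drop the assumption that few terms are active. Throughout this subsection, functions are real, $\nu\ge2$ and $p=2\nu/(\nu+1)\in(1,2)$. We use the Bohnenblust--Hille inequality on the Boolean cube \cite{Blei,DMP}: there is a constant $B_\nu$ such that, for every $d$ and all real coefficients $c_{\bu}$,
\begin{equation}\label{eq:BH}
\Big(\sum_{|\bu|\le\nu}|c_{\bu}|^p\Big)^{1/p}\le B_\nu\max_{z\in\{-1,1\}^d}\Big|\sum_{|\bu|\le\nu}c_{\bu}\prod_{i\in\bu}z_i\Big|.
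\end{equation}
Eskenazis and Ivanisvili \cite{EI} discovered that \eqref{eq:BH} allows one to learn bounded polynomials on the cube from $O(\log d)$ samples. The next lemma carries their idea over to wavelets.

\begin{lemma}\label{lem:BH}
Let $\phi\in L_\infty(\T^d)$ have superposition dimension at most $\nu$. For $j\ge0$ and $0\le k<2^j$ let $\lambda_{j,k}$ be a function on $\T$ with mean zero and $\norm{\lambda_{j,k}}_{L_1}\le1$. Put $\lambda_{\bj,\bk}=\prod_{i\in\bu(\bj)}\lambda_{j_i,k_i}(x_i)$. For every $\alpha>0$,
\[
\sum_{\bj}2^{-(1+\alpha)|\bj|_1}\sum_{\bk}|\langle\phi,\lambda_{\bj,\bk}\rangle|^p\le C(\nu,\alpha)\norm\phi_\infty^p.
\]
\end{lemma}
\begin{proof}
Select one of the functions, say $\lambda_i$, for each variable $x_i$. For $z\in\{-1,1\}^d$ and $t\in\mathbb R$ put
\[
q_{i,t}=1+tz_i\lambda_i+\tfrac{1-t}2\big(|\lambda_i|-\norm{\lambda_i}_{L_1}\big),\qquad
\Phi(t)=\int_{\T^d}\phi(x)\prod_{i=1}^dq_{i,t}(x_i)\,dx.
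\]
Each $q_{i,t}$ has integral one and is affine in $t$. As each ANOVA term of $\phi$ involves at most $\nu$ variables, $\Phi$ is a polynomial of degree at most $\nu$. For $|t|\le1/3$ all $q_{i,t}$ are nonnegative, so $|\Phi(t)|\le\norm\phi_\infty$. The extremal property of the Chebyshev polynomial $T_\nu$ gives $|\Phi(1)|\le T_\nu(3)\norm\phi_\infty\le6^\nu\norm\phi_\infty$. On the other hand,
\[
\Phi(1)=\sum_{|\bu|\le\nu}\Big\langle\phi,\prod_{i\in\bu}\lambda_i(x_i)\Big\rangle\prod_{i\in\bu}z_i.
\]
By \eqref{eq:BH}, the $p$-th powers of the moduli of these coefficients sum to at most $(6^\nu B_\nu\norm\phi_\infty)^p$. Now choose the $\lambda_i$ independently, with $\lambda_i=\lambda_{j,k}$ having probability $(1-2^{-\alpha})2^{-(1+\alpha)j}$, and take expectations.
\end{proof}

Write $f^\sharp=\sum_{\bu}\partial_{\bu}f_{\bu}$, where $\partial_{\bu}=\prod_{i\in\bu}\partial/\partial x_i$ is taken in the weak sense. Up to normalization, the condition $\norm{f^\sharp}_\infty\le1$ defines the classical class $\mathbf W^1_\infty$ of functions with bounded mixed derivative \cite{DTU}.

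\begin{theorem}\label{thm:bounded}
Let $f$ have superposition dimension at most $\nu$, and assume one of the following.
\begin{enumerate}
\item[(i)] $\norm f_\infty\le1$ and $\norm f_{H^s_{\mix}}\le1$ with $0<s<m$, and $0<\beta<s/(2\nu s+2)$.
\item[(ii)] $\norm{f^\sharp}_\infty\le1$, and $\beta=1/(2\nu)$.
\end{enumerate}
Then $E_N(f)\lesssim N^{-\beta}$. Consequently, for $0<a<1$, Algorithm~\ref{alg:1} reaches $\norm{f-\tilde f}\le a$ with probability at least $1-\delta$ from
\[
M\lesssim a^{-1/\beta}\log\frac{2d}{a\delta}
\]
samples. The constants depend only on $\psi$, $\nu$, $s$ and $\beta$.
\end{theorem}
\begin{proof}
Put $a_{\bj}=\norm{Q_{\bj}f}$. Suppose that $\sum_{\bj\in I}\omega_{\bj}^{1-p/2}a_{\bj}^p\le V^p$ for a set $I$ of levels. Let $\vartheta=VN^{-1/p}$ and $J=\{\bj\in I:a_{\bj}^2>\vartheta^2\omega_{\bj}\}$. Then
\begin{equation}\label{eq:stechkin}
\omega(J)\le V^p\vartheta^{-p}=N,\qquad
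\sum_{\bj\in I\setminus J}a_{\bj}^2\le\vartheta^{2-p}V^p=V^2N^{-1/\nu}.
\end{equation}
In particular $J\subseteq\D_{\nu,N}$. It remains to bound $V$.

In case (i) put $\phi=f$ and $r=0$, and write $\psi_{j,k}=c\,2^{-j/2}\lambda_{j,k}$ with $c=\norm\psi_{L_1}$. In case (ii) put $\phi=f^\sharp$ and $r=1$. The primitive $\Psi(x)=\int_{-\infty}^x\psi$ has compact support. Periodizing its dilates and subtracting their means, we can write $\psi_{j,k}=c\,2^{-3j/2}\lambda_{j,k}'$ with $c=2\norm\Psi_{L_1}$. In both cases the $\lambda_{j,k}$ satisfy the assumptions of Lemma~\ref{lem:BH}. After integration by parts in case (ii),
\[
|\langle f,\psi_{\bj,\bk}\rangle|=c^{|\bu(\bj)|}\,2^{-(1/2+r)|\bj|_1}|\langle\phi,\lambda_{\bj,\bk}\rangle|.
\]
The lower Riesz bound gives $a_{\bj}^2\le\gamma^{-|\bu(\bj)|}\sum_{\bk}|\langle f,\psi_{\bj,\bk}\rangle|^2$. Since $p\le2$, it follows that
\[
\omega_{\bj}^{1-p/2}a_{\bj}^p\lesssim2^{(1-p-rp)|\bj|_1}\sum_{\bk}|\langle\phi,\lambda_{\bj,\bk}\rangle|^p.
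\]

In case (ii), Lemma~\ref{lem:BH} with $\alpha=2p-2>0$ gives $V\lesssim1$ for the set of all levels, and \eqref{eq:stechkin} proves the claim. In case (i), take $I=\{\bj:|\bj|_1\le n\}$. The lemma gives $V\lesssim2^{n(1/\nu+\alpha/p)}$ for any $\alpha>0$. Together with \eqref{eq:jackson},
\[
E_N(f)\lesssim2^{-ns}+2^{n(1/\nu+\alpha/p)}N^{-1/(2\nu)}.
\]
Choose $2^n\le N^{\beta/s}<2^{n+1}$ and $\alpha$ so small that $\beta(2\nu s+2+2\nu\alpha/p)\le s$. The sample bound follows from Corollary~\ref{cor:wavelet} with $\eps=1$.
\end{proof}

The exponent in case (ii) cannot be improved.

\begin{proposition}\label{prop:lower2}
Let $K=\lceil(4M)^{1/\nu}\rceil$ and $d\ge\nu K$. For every method that uses $M$ independent samples there is an $f$ as in Theorem~\ref{thm:bounded}(ii) such that $\norm{f-\tilde f}\ge c(\nu)M^{-1/(2\nu)}$ with probability at least $3/4$.
\end{proposition}
\begin{proof}
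Label $\nu K$ of the variables as $x_{r,i}$, $r\in[\nu]$, $i\in[K]$. With a standard Gaussian vector $G\in\mathbb R^{K^\nu}$ put
\[
f=\theta\sum_{i_1,\dots,i_\nu}G_{i_1,\dots,i_\nu}\prod_{r=1}^\nu\sin(2\pi x_{r,i_r}),\qquad
\theta=\frac{(2\pi)^{-\nu}}{\sqrt{2K^\nu(\nu K+3)}}.
\]
The function $f^\sharp$ is a multilinear form in the cosines. Its supremum is attained at one of $2^{\nu K}$ sign patterns. The Gaussian tail bound gives $\P(\norm{f^\sharp}_\infty>1)\le2^{\nu K+1}e^{-\nu K-3}\le0.1$.

Given the nodes, the data are $M$ linear functionals of $G$. There is thus a subspace of dimension $k=K^\nu-M\ge\frac34K^\nu\ge3$ on which the component $G'$ of $G$ is standard Gaussian and independent of the data. For every fixed vector $z$ in this subspace,
\[
\P\big(\norm{G'-z}_{\ell_2}^2\le k/16\big)\le e^{15k/32}\,\E e^{-\frac{15}2\norm{G'-z}_{\ell_2}^2}\le e^{15k/32}\,4^{-k}\le0.1.
\]
With probability at least $0.8$, therefore, $f$ belongs to the class and
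$\norm{f-\tilde f}\ge\theta\,2^{-\nu/2}\sqrt k/4\gtrsim K^{-1/2}$. Fubini's theorem gives a fixed $f$ with the required property.
\end{proof}

\begin{remark}
The functions in this proof satisfy $\norm f_{H^s_{\mix}}=2^{s\nu/2}\norm f$. Normalizing them in $H^s_{\mix}$ shows that, without a bound on the supremum, the error stays above a positive constant until $M$ is of order $d^\nu$.
\end{remark}

\section{Computational cost and limitations}\label{sec:cost}
Algorithm~\ref{alg:1} solves at most $2N+2$ second-order cone programs, each with $50NL$ data points and at most $2N$ coefficients. We have assumed that they are solved exactly. All other operations are polynomial in $M$ and $|\D|$. Each node of a probe is used once. For wavelets, its contribution to a level involves only the boundedly many $\psi_{\bj,\bk}$ that do not vanish there, followed by a solve with the Gram matrix of that level.

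The running time still grows like $d^\nu$, since every candidate level is inspected. The absolute constants are far too large for practical use, and we report no numerical experiments. The competitors in \eqref{eq:EN} are unions of whole levels, so local refinement within a level is not covered. Finally, we do not claim that the exponent in Theorem~\ref{thm:bounded}(i) is optimal.

\end{document}
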